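# Topological Recursion Gives the Small Dispersion Expansion of KdV to All Orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borot and Eynard attached a formal Tau function to any spectral curve, and predicted that it describes solutions of integrable equations to all orders in the small dispersion limit. We prove this prediction for the Korteweg–de Vries hierarchy. To a real Schwartz initial datum we associate hyperelliptic spectral curves which follow the Whitham flows. Their Tau function is the complete asymptotic expansion of the tau function of the exact solution at every regular time, in any genus. The datum need not be analytic and may have any number of humps. If it has countably many critical points, almost every time is regular.

*Key words:* small dispersion; topological recursion; Tau function; Whitham equations; Sato formula

## 1 Introduction

When $\hbar$ is small, the solution of
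$$u_t-6uu_x+\hbar^2u_{xxx}=0,\qquad u|_{t=0}=u_0,\tag{1.1}$$
steepens and then breaks into oscillations of wavelength $\hbar$. Locally they resemble finite-gap solutions, whose curve and genus change with $(x,t)$. This article determines all the corrections to that picture.

### 1.1 Goal and motivations

Building on [15, 16], Borot and Eynard [4] defined a series $\mathcal T[\mathcal S]$ in $\hbar=1/N$ from the topological recursion and the theta function of a spectral curve $\mathcal S$. They conjectured that it satisfies the Hirota equations, and this was proved in [1]. Their further aim was to predict the full expansion of actual solutions of (1.1) in any genus [4, Sections 1.1 and 10]. A formal identity does not settle this: one has to find the curve from $u_0$ and to bound the error.

We treat the whole hierarchy, with times $\mathbf t=(t_0,\dots,t_r)$, where $t_0=x$, $t_1=4t$ and $r$ is arbitrary. It expresses the compatibility of
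$$\hbar^2\partial_x^2\psi=(u-\lambda)\psi,\qquad \partial_{t_l}\psi=b_l\,\partial_x\psi-\tfrac12(\partial_xb_l)\psi,\tag{1.2}$$
where $b_l=\lambda^l+\cdots$ are the Gelfand–Dickey polynomials. The datum $u_0$ is a real Schwartz function independent of $\hbar$. By inverse scattering, the solution is global and remains Schwartz. Put $k=\sqrt\lambda$ and $\Xi=\sum_lt_lk^{2l+1}$. The Jost solutions $\psi_\pm$ of (1.2) behave like $k^{-1/2}e^{\pm i\Xi/\hbar}$ as $x\to\pm\infty$. The tau function $\tau$ of the solution is defined, up to a constant factor, by Sato's formula for the large $k$ expansion [12]:
$$k^{1/2}e^{-i\Xi/\hbar}\psi_+\simeq\frac{\tau(\mathbf t+[k])}{\tau(\mathbf t)},\qquad [k]_l=\frac{i\hbar}{(2l+1)k^{2l+1}}.\tag{1.3}$$
In particular $u=-2\hbar^2\partial_x^2\ln\tau$.

Definition 3.7 introduces an open set of *regular* times. On this set, Definition 4.3 gives a real hyperelliptic spectral curve $\mathcal S(\mathbf t)$. Its moduli are power series in $\hbar^2$ and solve the Whitham equations.

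**Theorem 1.1.** *Locally uniformly on the set of regular times, and to all orders in $\hbar$,*
$$\partial_{t_l}\ln\tau\sim\partial_{t_l}\ln\mathcal T[\mathcal S(\mathbf t)]\qquad(l\ge0).$$
*These expansions may be differentiated. In particular,*
$$u\sim-2\hbar^2\partial_x^2\ln\mathcal T[\mathcal S(\mathbf t)].$$
*For $\lambda$ in compact subsets of the upper half-plane, $e^{-i\Omega/\hbar}\psi_+\sim\hat\psi_+$, where $e^{i\Omega/\hbar}\hat\psi_+$ is the Baker–Akhiezer function of $\mathcal S(\mathbf t)$ defined in Section 5.2.*

The right-hand sides have the form $\sum_n\hbar^nf_n(\mathbf t,\boldsymbol\varphi)$. The $f_n$ are smooth, and periodic in a real phase $\boldsymbol\varphi$ which is itself a series in $\hbar^{-1},\hbar,\hbar^3,\dots$ The sign $\sim$ means that, for every $L$, the error is $O(\hbar^L)$ once all series are truncated far enough.

**Theorem 1.2.** *Suppose that $u_0$ has at most countably many critical points. For all $t_1,\dots,t_r$, the values of $x$ for which $\mathbf t$ is not regular form a closed set of Hausdorff dimension at most $2/3$.*

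This covers all nonzero real analytic data and all Morse data.

The closest earlier results concern data with one hump. Lax and Levermore [22] found the weak limit. Venakides [27], and Deift, Venakides and Zhou [11], found the leading oscillatory term. These works replace the scattering data by their WKB approximation. Claeys and Grava [8] treated exact analytic data at the breaking point and at the edges of the oscillatory zone. Higher orders were justified before breaking in [23], and formal modulated series go back to works such as [20]. Related results are the leading term for the Benjamin–Ono equation with rational data [3] and the full expansion of multi-cut matrix integrals [6]. We know of no earlier proof of an expansion beyond leading order inside the oscillatory zone of (1.1).

### 1.2 Outline of the article

We do not estimate scattering data. For each $\lambda$ we select a point $Y(\lambda)$ of the initial line, and study the transfer matrix of (1.2) from that point to $\mathbf t$. It solves a $\bar\partial$-equation whose coefficient involves only $u_0$ and $Y$. For the right $Y$ it is polynomially bounded in $1/\hbar$, and the topological recursion solves the same equation up to $O(\hbar^\infty)$.

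Section 2 recalls WKB analysis. Sections 3 and 4 construct $Y$ and the curve. Section 5 shows that the Baker–Akhiezer function of the recursion has an exact Airy form at each ramification point. Section 6 proves Theorem 1.1, and Appendix A proves Theorem 1.2. The use of local Airy models is inherited from the Deift–Zhou method, and that of $\bar\partial$-estimates for non-analytic data from [24].

## 2 WKB analysis of the initial datum

### 2.1 Notations

Put $\lambda_-=\inf u_0\le0$, $\lambda_+=\sup u_0\ge0$, $\eta=\operatorname{Im}\lambda$ and $f^+=\max(f,0)$. The roots $\sqrt{\lambda-c}$ have nonnegative imaginary part, and on the real axis they are limits from the upper half-plane $\mathbb C_+$. We write $\sigma_1,\sigma_3$ for the Pauli matrices and $\langle\lambda\rangle=1+|\lambda|$.

A function is *even* if $f(\bar\lambda)=f(\lambda)$. It is *flat* if it is smooth and vanishes to infinite order on the real axis. Near a real point, $\mathcal O$ denotes the smooth functions with $f(\bar\lambda)=\overline{f(\lambda)}$ and $\bar\partial f$ flat. Every smooth real function on the axis has an extension in $\mathcal O$.

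### 2.2 WKB series

Let $P=\sum\hbar^{2n}P_n(y,\lambda)$, with $P_0=\sqrt{\lambda-u_0(y)}$, solve $P^2=\lambda-u_0+\hbar^2P^{1/2}\partial_y^2P^{-1/2}$. For $n\ge1$, $P_n$ is a combination of $P_0^{-2n-1},P_0^{-2n-3},\dots,P_0^{1-6n}$ with real Schwartz coefficients. Set
$$S=\sum\hbar^{2n}S_n=ky-\int_y^\infty(P-k),\qquad U=P^{-1/2}\begin{pmatrix}1&1\\ iP-\frac{\hbar P_y}{2P}&-iP-\frac{\hbar P_y}{2P}\end{pmatrix}.$$
Thus $\det U=-2i$. If $P$ is truncated after $P_M$, the matrix $V=Ue^{i\sigma_3S/\hbar}$ satisfies
$$\hbar\partial_yV=\begin{pmatrix}0&1\\u_0-\lambda+\mathsf r&0\end{pmatrix}V,\qquad \mathsf r=O\big(\hbar^{2M+2}(|P_0|^{-2M-2}+|P_0|^{-6M-4})\big),\tag{2.1}$$
as long as $\hbar|P_0|^{-3}$ is small. For $\lambda\in\overline{\mathbb C}_+$ away from $[\lambda_-,\lambda_+]$, the Liouville–Green estimate [25, Chapter 6] gives on the initial line, uniformly in $y\in\mathbb R$,
$$\binom{\psi_+}{\hbar\partial_y\psi_+}=U\left[\binom10+O\big(\hbar^M\langle k\rangle^{-M}\big)\right]e^{iS/\hbar}.\tag{2.2}$$

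The function $s_y=\operatorname{Im}S_0(y,\cdot)$ is continuous and even on $\mathbb C$. It is harmonic off $[\lambda_-,\infty)$, vanishes on $[\lambda_+,\infty)$, and equals $y\operatorname{Im}k+o(1)$ at infinity. For $y<y'$, the difference
$$s_{y'}-s_y=\int_y^{y'}\operatorname{Im}\sqrt{\lambda-u_0}\ \ge\ (y'-y)\operatorname{Im}\sqrt{\lambda-\lambda_-}\tag{2.3}$$
is subharmonic on $\mathbb C$. On bounded sets, $\operatorname{Im}\sqrt{\lambda-\lambda_-}\ge c|\eta|$.

### 2.3 Turning points

The equation $\hbar^2f''=\zeta f$ has the formal solutions $a=(\Lambda')^{-1/2}e^{-\Lambda/\hbar}$ and $b=(\Lambda')^{-1/2}e^{\Lambda/\hbar}$, where $\Lambda=\frac23\zeta^{3/2}+\frac5{48}\hbar^2\zeta^{-3/2}+\cdots$. It has the true solutions
$$\mathsf a=2\sqrt\pi\,\hbar^{-1/6}\mathrm{Ai}(\hbar^{-2/3}\zeta),\qquad \mathsf b=\sqrt\pi\,\hbar^{-1/6}\mathrm{Bi}(\hbar^{-2/3}\zeta).$$
For $\varkappa=\pm1$, let $\hat{\mathsf A}_\varkappa$ and $\mathsf A_\varkappa$ have first rows $(a,i\varkappa b)$ and $(\mathsf a,i\varkappa\mathsf b)$. Their second rows are obtained by applying $\hbar\partial_\zeta$. The classical expansions [25, Chapter 11] say that $\mathsf A_\varkappa\mathsf C\sim\hat{\mathsf A}_\varkappa$, column by column, where
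$$\mathsf C=\begin{pmatrix}1&\frac12\\0&1\end{pmatrix}\ \text{ if }-\tfrac\pi3<\varkappa\arg\zeta<\pi,\qquad \mathsf C=\begin{pmatrix}\frac12&\frac12\\-1&1\end{pmatrix}\ \text{ if }\tfrac\pi3<\varkappa\arg\zeta<\tfrac{5\pi}3.\tag{2.4}$$
These two matrices do not depend on $\varkappa$.

A *chart* $(I,D)$ consists of a compact interval $I$ on which $u_0'$ has a constant sign $\varepsilon=\pm1$, and a disc $D$ centred on the axis, with $\bar D\cap\mathbb R$ interior to $u_0(I)$. In a chart, for real $\lambda$, the Langer–Cherry equation
$$\zeta\zeta_y^2-\tfrac{\hbar^2}2\{\zeta;y\}=u_0-\lambda$$
has a solution $\zeta=\sum\hbar^{2n}\zeta_n$ with smooth real coefficients, such that $\zeta_0=(u_0-\lambda)g$ with $g>0$ [7]. Extend $g$ and the $\zeta_n$, $n\ge 1$, to $\bar D$ in the class $\mathcal O$, keeping $\operatorname{Re}g>0$. On $\overline{\mathbb C}_+$ we take $\zeta_0^{1/2}=-iP_0g^{1/2}$.

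The series $i\varepsilon\partial_y\Lambda(\zeta)$ obeys the recursion defining $P$ up to flat terms. Division by $u_0-\lambda$ preserves flatness, so it equals $P$ up to flat terms. Let $y^*$ be the end of $I$ where $u_0$ is larger, and put $G_I=S(y^*,\cdot)-i\varepsilon\Lambda(\zeta(y^*,\cdot))$. Up to flat terms in each coefficient,
$$S-G_I=i\varepsilon\Lambda(\zeta),\qquad Ue^{i\sigma_3(S-G_I)/\hbar}K_\varepsilon=\Gamma\,\hat{\mathsf A}_-(\zeta).\tag{2.5}$$
Here $K_+=e^{i\pi\sigma_3/4}$, $K_-=\sigma_1K_+$, and $\Gamma=\left(\begin{smallmatrix}f&0\\\hbar f_y&f\zeta_y\end{smallmatrix}\right)$ with $f=(\varepsilon\zeta_y)^{-1/2}$.

## 3 The spectral curve at leading order

### 3.1 The limiting phase

The following definition plays the role of the Lax–Levermore variational problem. Its form is borrowed from Kruzhkov's entropy conditions [21].

**Definition 3.1.** A *phase* at time $\mathbf t$ is a continuous function $w:\mathbb C\to\mathbb R$ which vanishes on $[\lambda_+,\infty)$, equals $\operatorname{Im}\Xi+o(1)$ at infinity, and is such that $|w-s_y|$ is subharmonic for every $y$.

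For continuous $f$, the function $|f|$ is subharmonic exactly when $f^+$ and $(-f)^+$ are.

**Proposition 3.2.** *There is exactly one phase. It is even, harmonic off $[\lambda_-,\infty)$, and continuous in $\mathbf t$, locally uniformly in $\lambda$. On each disc it lies between two of the $s_y$. If $w,w'$ correspond to $x<x'$, the other times being equal, then*
$$w'-w\ge(x'-x)\operatorname{Im}\sqrt{\lambda-\lambda_-}.\tag{3.1}$$

*Proof. Barriers.* Put $\kappa=\sqrt{\lambda-\lambda_+}$ and write $\Xi=\beta\kappa+\Xi_1(\kappa)+o(1)$, where $\Xi_1$ is a real odd polynomial without linear term. Choose $C$ such that $h_\pm=\operatorname{Im}(\Xi_1\pm C\kappa)$ satisfy $\pm h_\pm\ge0$ on an open disc $D_0\supset[\lambda_-,\lambda_+]$.

Let $f$ be upper semicontinuous, nonpositive on $[\lambda_+,\infty)$ and subharmonic off $[\lambda_-,\infty)$, with $f^+$ subharmonic on $\mathbb C$. Then
$$f\le h_++o(1)\ \text{ at infinity}\quad\Longrightarrow\quad f\le h_+.\tag{3.2}$$
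Indeed $(f-h_+)^+$ is subharmonic off $[\lambda_+,\infty)$, since it equals $(f^+-h_+)^+$ on $D_0$. It vanishes on that half-line and at infinity.

Put $\underline w=s_{\beta+C}+h_-$ and $\overline w=s_{\beta-C}+h_+$. Each $(\underline w-s_y)^+$ is subharmonic. To see this near $[\lambda_-,\lambda_+)$, use (2.3) if $y\le\beta+C$, and note that the function vanishes on $D_0$ otherwise.

*Existence.* Let $\mathcal F$ consist of the upper semicontinuous $v\ge\underline w$ which vanish on $[\lambda_+,\infty)$, equal $\operatorname{Im}\Xi+o(1)$, and have all $(v-s_y)^+$ subharmonic. Letting $y\to-\infty$ shows that such a $v$ is subharmonic off $[\lambda_-,\infty)$. By (3.2), $v\le\overline w$. Hence the upper regularization $w$ of $\sup\mathcal F$ belongs to $\mathcal F$.

Fix $y$ and a disc $D$, and let $h\ge0$ be the Poisson integral of $(s_y-w)^+$. For every $y'$, the function $(s_y-h-s_{y'})^+$ is subharmonic in $D$: it vanishes if $y'\ge y$, and (2.3) applies otherwise. Also $\limsup(s_y-h)\le w$ on $\partial D$. Replacing $w$ by $\max(w,s_y-h)$ in $D$ therefore gives a member of $\mathcal F$. By maximality,
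$$(s_y-w)^+\le h\quad\text{in }D.\tag{3.3}$$

On a large circle, (2.3) gives $s_{y_1}\le\underline w\le\overline w\le s_{y_2}$ for some $y_1,y_2$. The maximum principle and (3.3) give $s_{y_1}\le w\le s_{y_2}$ inside. There $w-s_{y_1}$ is subharmonic. By (3.3), $s_{y_2}-w$ agrees almost everywhere with a subharmonic function. These two subharmonic functions add up to the continuous subharmonic function $s_{y_2}-s_{y_1}$, so both are continuous. Now (3.3) shows that $w$ is a phase.

*Comparison.* Any phase is harmonic off $[\lambda_-,\infty)$, as we see by letting $y\to\pm\infty$. By (3.2) it lies between $\underline w$ and $\overline w$, hence locally between two $s_y$.

Let $w,w'$ be phases, possibly at different times. At a point where $w>w'$, choose $y$ with $w>s_y>w'$. Nearby, $w-w'=(w-s_y)^++(s_y-w')^+$. So $|w-w'|$ is subharmonic. This gives uniqueness, hence evenness, and $w'\ge w$ when $x'>x$. The minimum principle off $[\lambda_-,\infty)$ then gives (3.1). Continuity in $\mathbf t$ follows by applying (3.2) to $\pm(w'-w)$, with $\pm(\Xi'-\Xi)$ in place of $\Xi$ and a small $C\ge|\beta|$. ∎

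Let $\Omega_0$ be the holomorphic function on $\mathbb C_+$ with imaginary part $w$ which is imaginary on $(-\infty,\lambda_-)$. By reflection, $\Omega_0-\Xi$ is a convergent odd series in $1/k$.

### 3.2 The foot function

For $\lambda\notin\mathbb R$, there is a unique real $Y(\lambda)$ with
$$w(\lambda)=s_{Y(\lambda)}(\lambda).\tag{3.4}$$
We call $Y$ the *foot function*. The next two lemmas control it near the axis. They adapt the barrier argument and the separation of phases known for thin obstacle problems [2, 9, 17]. In both, $D_\rho$ is the disc of radius $\rho$ around a real point $\lambda_0$. The functions are continuous, even, harmonic off the axis, and have subharmonic modulus.

**Lemma 3.3.** *If $f\le\delta(\rho-4|\eta|)$ on $\bar D_\rho$ for some $\delta>0$, then $f\le0$ on $D_{\rho/2}$.*

*Proof.* For real $p\in D_{\rho/2}$, let $h=\frac{4\delta}\rho\operatorname{Re}(\lambda-p)^2$. On $|\lambda-p|=\rho/2$ we have $h=\delta\rho-8\delta\eta^2/\rho\ge f$. Since $h\ge0$ on the axis, $f-h$ is subharmonic wherever it is positive. Thus $f\le h\le0$ on the vertical diameter through $p$. ∎

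**Lemma 3.4.** *Suppose that $f_{i+1}-f_i\ge c|\eta|$ for $i=1,2,3$, with $c>0$. Then $f_1\le0$ near $\lambda_0$, or $f_4\ge0$ near $\lambda_0$.*

*Proof.* Suppose not. Put $g_1=f_2^+$ and $g_2=(-f_3)^+$, and let $M_i(\rho)$ be the maximum of $g_i$ on $\bar D_\rho$. Lemma 3.3, applied to $f_1$ and $-f_4$, gives $M_i(\rho)>c\rho/4$.

The disjoint sets $\{g_i>0\}$ therefore meet every small circle, with angular measures $\vartheta_i(\rho)$. The Carleman–Tsuji estimate [26, Theorem III.67] states that
$$M_i(\rho)\le C\exp\Big(-\pi\int_{2\rho}^{\rho_0}\frac{ds}{s\,\vartheta_i(s)}\Big).$$
Since $\pi/\vartheta_1+\pi/\vartheta_2\ge4\pi/(\vartheta_1+\vartheta_2)\ge2$, we get $M_1M_2\le C\rho^2$. Hence $M_1\le C\rho$.

Consider the arc of radius $\rho$ with arguments in $[\pi/8,7\pi/8]$. If some $g_i$ vanishes on it, then $\vartheta_i\le\pi/2$ and $\pi/\vartheta_1+\pi/\vartheta_2\ge5/2$. Otherwise $f_2$ takes on this arc a positive value and a value below $-c'\rho$, where $c'=c\sin(\pi/8)$. Harnack's inequality for $2C\rho-f_2$ bounds $|\nabla f_2|$ on the arc, independently of $\rho$. So $-c'\rho\le f_2\le0$ on a subarc whose angle is bounded below, and both $g_i$ vanish there.

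In all cases $\pi/\vartheta_1+\pi/\vartheta_2\ge2+\delta$ for a fixed $\delta>0$. Then $M_1M_2\le C\rho^{2+\delta}$, a contradiction. ∎

**Proposition 3.5.** *$Y$ extends continuously to all $(\mathbf t,\lambda)$, and is strictly increasing in $x$.*

*Proof.* Only real points $\lambda_0$ need attention. The function $Y$ is locally bounded. If $\liminf Y<\limsup Y$ at $\lambda_0$, choose $y_1>\dots>y_4$ strictly between them. The functions $w-s_{y_i}$ contradict Lemma 3.4.

If $y<Y(\lambda_0)$, then $s_y-w\le-c|\eta|$ on some $D_\rho$. By Lemma 3.3, $s_y\le w'$ on $D_{\rho/2}$ for all nearby times. With the symmetric bound, this gives joint continuity.

By (3.1), $Y$ is nondecreasing in $x$. Suppose that $Y(\lambda_0)=y$ at $x_0<\dots<x_5$. Apply Lemma 3.4 to $w_{x_i}-s_y$, $1\le i\le4$. By symmetry we may assume $w_{x_4}\ge s_y$ near $\lambda_0$. Then $s_{y+\delta}-w_{x_5}\le C\delta-c|\eta|$ on a fixed disc. For small $\delta$, Lemma 3.3 gives $Y(\lambda_0)\ge y+\delta$ at $x_5$, a contradiction. ∎

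### 3.3 Bands, gaps and edges

A real $\lambda$ lies in a *band* if $\lambda>u_0(Y(\lambda))$, and in a *gap* if $\lambda<u_0(Y(\lambda))$. Otherwise it is an *edge*.

If $y'<Y(\lambda_0)<y''$, then $w-s_{y'}$ and $s_{y''}-w$ are nonnegative and subharmonic near $\lambda_0$. Take $y',y''$ close together. The sum of the two functions vanishes on the axis if $\lambda_0$ is in a band, and is harmonic if $\lambda_0$ is in a gap. The same then holds for each term. So, for $y$ near $Y(\lambda_0)$, the function $\Omega_0-S_0(y,\cdot)$ is holomorphic at $\lambda_0$. It is real along a band and has constant real part along a gap.

An edge with $u_0'(Y)\ne0$ lies in a chart which is *adapted*, meaning that $Y(\bar D)$ is interior to $I$. On $D\cap\mathbb C_+$, put $q=\partial_\lambda(\Omega_0-G_{I,0})$, where $G_{I,0}$ is the leading term of $G_I$. By (2.5) and (3.4),
$$v:=\varepsilon\operatorname{Im}(\Omega_0-G_{I,0})=\tfrac23\operatorname{Re}\zeta_0(Y,\lambda)^{3/2}+O(\eta^\infty).\tag{3.5}$$
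On the axis, $v$ is positive in the gaps and zero elsewhere.

**Lemma 3.6.** *The function $\Omega_0-G_{I,0}$ is continuous up to the axis, and $Q=q^2$ extends to $D$ in the class $\mathcal O$. On the axis, $\varepsilon\operatorname{Re}q\le0$. Moreover $Q\ge0$ in bands, $Q\le0$ in gaps, and $Q=0$ at edges.*

*Proof.* The Laplacian of $\varepsilon(s_{y^*}-w)$ is a positive measure. It is dominated by the Laplacian of $\int_I\operatorname{Im}\sqrt{\lambda-u_0}$, which has a bounded density on the axis because $u_0'\ne0$. So it has a bounded density $\varrho$, which vanishes in the gaps.

Hence $q$ is a Cauchy integral of $\varrho$ plus a smooth function. It has boundary values in $L^2_{\rm loc}$, with $\varepsilon\operatorname{Re}q=-\varrho/2$. Also $\Omega_0-G_{I,0}$ is continuous, and absolutely continuous on the axis. Almost everywhere on $\{v=0\}$ we have $\varepsilon\operatorname{Im}q=v'=0$. So $Q$ has real boundary values in $L^1_{\rm loc}$. Its Schwarz extension has a flat $\bar\partial$-derivative, namely $2q\,\bar\partial q$ in $\mathbb C_+$. It is therefore smooth, and its signs in bands and gaps follow.

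Suppose that $Q(\lambda_0)\ne0$ at an edge. Then $v$ is $C^1$ there, and its restriction to the axis has a minimum. Thus $\varepsilon q(\lambda_0)<0$, and $v(\lambda_0+i\eta)\le-c\eta$. But $\zeta_0(Y,\lambda)\to0$ and $\operatorname{Im}\zeta_0=O(\eta)$, so (3.5) gives $v\ge-o(\eta)$. This is a contradiction. ∎

The restriction of $Q$ to the axis does not depend on the chart.

**Definition 3.7.** A time is *regular* if $u_0'(Y)\ne0$ and $Q'\ne0$ at every edge.

At a regular time, each edge is isolated and separates a band from a gap. The edges form a compact set, so they are $a_0<\dots<a_{2\mathfrak g}$. Gap $0$ is $(-\infty,a_0)$, and gap $m$ is $(a_{2m-1},a_{2m})$.

Regularity is an open condition, and the $a_j$ are continuous. Indeed, at nearby times all edges lie close to the $a_j$, in the same adapted charts. The proof of Lemma 3.6 bounds $Q$ in $C^\infty$ uniformly, and $Q$ is continuous in $\mathbf t$ off the axis. So it is continuous in $C^\infty$, and keeps a single simple zero near each $a_j$.

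## 4 The spectral curve to all orders

We work near a regular time, with adapted charts $(I_j,D_j)$ and signs $\varepsilon_j$ at the edges. Put $\Upsilon=\prod_j\sqrt{\lambda-a_j}$. It is real on the bands and imaginary on the gaps.

### 4.1 A scalar problem

Call a function on $\overline{\mathbb C}_+$ *admissible* if it is continuous away from the edges, real on the bands, and of constant real part on each gap. Let $p_l=k^{2l+1}+O(1/k)$ be the integral from $a_0$ of $d\lambda/\Upsilon$ times a real polynomial, normalized to have zero increment over each finite gap. It is admissible.

**Lemma 4.1.** *Let $g$ be smooth on $\overline{\mathbb C}_+$, compactly supported, and flat near the edges. There is a unique continuous admissible $f$ with $\bar\partial f=g$ and $f=\Xi+o(1)$. Near $a_j$ it equals a real constant plus $\Upsilon h_j$, with $h_j\in\mathcal O$. These objects depend smoothly on $g$, $\Xi$ and the $a_j$.*

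*Proof.* Extend $g/\Upsilon$ by Schwarz symmetry, and let $h$ be its Cauchy transform. It is continuous, real on the axis, and in $\mathcal O$ near the edges. At infinity, $\Upsilon h$ is a real odd Laurent series in $k$. Add to $\Upsilon h$ the combination of the $p_l$ which gives the required growth.

For a solution of the homogeneous problem, $\operatorname{Im}f$ extends harmonically across the gaps. It vanishes on the bands and at infinity, so $f=0$. ∎

Near a real $\lambda_0$ which is not an edge, call a series *neutral* if its coefficients are smooth up to the axis, and are real on bands and imaginary on gaps. For $y,y'$ near $Y(\lambda_0)$, the following are neutral:

- $S(y,\cdot)-S(y',\cdot)$;
- $S(y,\cdot)-G_{I_j}$, if $\lambda_0\in D_j$;
- $S(y,\cdot)$, if $\lambda_0\notin[\lambda_-,\lambda_+]$.

A real partition of unity therefore gives a series $G=\sum\hbar^{2n}G_n$ which equals $G_{I_j}$ near $a_j$, vanishes for large $\lambda$, and makes $S(y,\cdot)-G$ neutral near every such $\lambda_0$. The same $G$ serves at nearby times. Each $\bar\partial G_n$ satisfies the hypothesis of Lemma 4.1.

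### 4.2 Corrected moduli and Whitham equations

**Proposition 4.2.** *There is a series $\Omega=\sum_{n\ge0}\hbar^{2n}\Omega_n=\Xi+O(1/k)$, holomorphic in $\mathbb C_+$, such that $\Omega-G$ has admissible coefficients and, near an endpoint $a_j$ of gap $m$,*
$$\Omega-G=c_m+\tfrac23i\varepsilon_j\xi_j^{3/2},\qquad c_m\in\mathbb R[[\hbar^2]],\quad\xi_j\in\mathcal O[[\hbar^2]].\tag{4.1}$$
*The leading term $\xi_{j,0}$ has a simple zero at $a_j$ and is positive on the gap, and $c_0=0$. Everything is smooth in $\mathbf t$. If $a_j(\hbar)$ is the formal zero of $\xi_j$, then*
$$\partial_{t_l}\Omega=p_l(\lambda;a_0(\hbar),\dots,a_{2\mathfrak g}(\hbar)).\tag{4.2}$$

*Proof.* By Section 3.3, $\Omega_0-G_0$ is the function $f$ of Lemma 4.1 with $g=-\bar\partial G_0$. Since $Q$ has a simple zero, $h_j(a_j)=0\ne h_j'(a_j)$. As $v>0$ on the gap, this gives (4.1) at order zero.

For smoothness, let the $a_j$ in Lemma 4.1 vary freely. At their true values, $\partial_{a_i}f$ is continuous and solves the homogeneous problem, so it vanishes. Hence $\partial_{a_i}h_j=h_j/(2(\lambda-a_i))$. The equations $h_j(a_j)=0$ thus have the invertible Jacobian $\frac32\operatorname{diag}(h_j'(a_j))$. Their continuous solution $a_j(\mathbf t)$ is smooth.

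At order $n\ge1$, the right side of (4.1) is $c_{m,n}+i\varepsilon_j\xi_{j,0}^{1/2}\xi_{j,n}$ plus a known term in $\Upsilon(\lambda-a_j)^{-n}\mathcal O$. Multiply the known terms by real cutoffs, and call their sum $f^\circ$. Apply Lemma 4.1 with $g=-\bar\partial(G_n+f^\circ)$ and $\Xi=0$, and put $\Omega_n=G_n+f^\circ+f$. The local form of $f$ defines $c_{m,n}$ and $\xi_{j,n}$.

Near $a_j$, both sides of (4.2) are a real constant plus $\Upsilon(\lambda;\mathbf a(\hbar))$ times an element of $\mathcal O[[\hbar^2]]$. The first nonzero coefficient of their difference would thus be a continuous solution of the homogeneous problem. So the difference vanishes. ∎

The same uniqueness argument shows that $\Omega$ does not depend on the auxiliary choices. Equation (4.2) is the Whitham hierarchy in the form of [18, 20].

**Definition 4.3.** The spectral curve $\mathcal S(\mathbf t)$ is $\Upsilon^2=\prod_j(\lambda-a_j(\hbar))$, with the function $\lambda$ and the formal germs
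$$\omega_1^{(0)}=i\,d(\Omega-G)=-\varepsilon_j\xi_j^{1/2}d\xi_j\quad\text{at }a_j(\hbar).$$
Its filling fractions are zero and its $\mathcal B$-periods are $-2ic_m$. We put $\varphi_m=-c_m/(\pi\hbar)$.

The corrections to the moduli are needed. In genus zero, Theorem 1.1 reads $u=a_0-\frac{\hbar^2}{12}\partial_x^2\ln\partial_xa_0+\cdots$, which is the quasi-triviality formula of [13]. So $a_0(\hbar)$ differs from $u_0$ even on the initial line.

### 4.3 Regularity of the foot function

**Lemma 4.4.** *$Y$ is locally Lipschitz and $|\nabla Y|$ grows at most polynomially. Near $a_j$ in $\overline{\mathbb C}_+$, the modulus $|\zeta_0(Y,\lambda)|$ is comparable to $|\lambda-a_j|$. At each such $\lambda$, the angles $|\arg\zeta_0(Y,\lambda)|$ and $|\arg\xi_{j,0}|$ lie together in one of the two ranges of (2.4), at a distance from its ends which is bounded below.*

*Proof.* Away from the edges, apply the implicit function theorem to (3.4). Near a gap or a band, first subtract a fixed $s_y$ from both sides. Near a band, also divide by $\eta$. Near infinity, divide by $\operatorname{Im}k$; the $y$-derivative is then $1+O(k^{-2})$ and the other derivatives grow polynomially.

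Near $a_j$, write $\lambda=a_j+\rho(\pm\cos\vartheta+i\sin\vartheta)$, with $\vartheta=0$ on the band. Replace $y$ by the real variable $\mu$ defined by $\lambda-u_0(y)=\rho(\mu+i\sin\vartheta)$. Equation (3.4) says that $\operatorname{Re}\zeta_0^{3/2}=\operatorname{Re}\xi_{j,0}^{3/2}$ up to a flat term. After division by $\rho^{3/2}$, it is smooth wherever $\mu+i\sin\vartheta\ne0$. At $\rho=0$ it becomes
$$\operatorname{Im}(\mu+i\sin\vartheta)^{3/2}=C\sin(3\vartheta/2),\qquad C>0.$$
For $0<\vartheta\le\pi$ this has a unique root, which is simple, and negative at $\vartheta=\pi$. At $\vartheta=0$, division by $\vartheta$ gives the simple root $\mu=C^2$. So $\mu$ is smooth on $[0,\rho_0]\times[0,\pi]$, and $\mu+i\sin\vartheta$ does not vanish. The claims follow, using the second range of (2.4) for small $\vartheta$ and the first one otherwise. ∎

These bounds are locally uniform in $\mathbf t$.

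## 5 Tau function and Baker–Akhiezer functions

In this section, the $a_j$, the Taylor coefficients of the $\xi_j$ and $\boldsymbol\varphi\in\mathbb R^{\mathfrak g}$ are independent real parameters. Each coefficient of each series depends analytically on finitely many of them. We may therefore assume the $\xi_j$ convergent, and substitute Definition 4.3 afterwards.

### 5.1 Topological recursion and the Tau function

Let $z\mapsto z^*$ be the hyperelliptic involution. The physical sheet is the plane cut along the bands. The cycle $\mathcal A_m$ covers gap $m$, from left to right on that sheet. The cycle $\mathcal B_m$ surrounds counterclockwise the bands to its left. Let $d\mathbf u$ and $B$ be the $\mathcal A$-normalized holomorphic forms and Bergman kernel. The period matrix $\Pi$ is imaginary. By Poisson summation, $\theta=\theta(\cdot\,|\Pi)$ is positive on $\mathbb R^{\mathfrak g}$.

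Let $\omega_n^{(h)}$ be the forms given by the topological recursion [16] at $a_0,\dots,a_{2\mathfrak g}$. We use the kernel $\frac12\int_{z^*}^zB(z_0,\cdot)\big/\big(\omega_1^{(0)}(z)-\omega_1^{(0)}(z^*)\big)$. This sign, opposite to the one printed in [4], is the one for which the loop equations below hold.

We use the following facts [5, 16]. For $2h-2+n>0$, the forms are symmetric and odd under $*$. They have poles only at the $a_j$, no residues and no $\mathcal A$-periods. The quadratic loop equations say that
$$\omega_{n+2}^{(h-1)}(z,z^*,J)+\sum_{h'+h''=h,\ J'\sqcup J''=J}\omega^{(h')}_{1+|J'|}(z,J')\,\omega^{(h'')}_{1+|J''|}(z^*,J'')\tag{5.1}$$
is $d\lambda^2$ times a function holomorphic at $a_j$.

A *cycle* is a linear functional on $1$-forms. For a cycle $\ell$, put
$$W(\ell)=\sum_{n\ge1,\ 2h-2+n>0}\frac{\hbar^{2h-2+n}}{n!}\,\omega_n^{(h)}(\ell,\dots,\ell),$$
$$\mathcal Z(\ell)=\sum_{\mathbf n\in\mathbb Z^{\mathfrak g}}\exp\Big(i\pi\,\mathbf n\cdot\Pi\mathbf n+2\pi i\,\mathbf n\cdot(\boldsymbol\varphi+\ell(d\mathbf u))+W(\ell+\mathbf n\cdot\mathcal B)\Big).$$
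The lattice sum converges at each order in $\hbar$, and $\mathcal Z(0)=\theta(\boldsymbol\varphi)+O(\hbar)$ is invertible. The Tau function of [4, Section 5.2], with zero characteristics, is
$$\mathcal T=\exp\Big(\sum_{h\ge0}\hbar^{2h-2}F_h\Big)\,\mathcal Z(0).$$

The cycle dual to $t_l$ is $\alpha_l(\omega)=-i\operatorname{Res}_\infty k^{2l+1}\omega$. It satisfies $B(\cdot,\alpha_l)=i\,dp_l$. Taking the $\mathcal B_m$-period gives
$$\overline{ip_l}-ip_l=2\pi i\,\alpha_l(du_m)\quad\text{on gap }m.\tag{5.2}$$
Along $\mathcal S(\mathbf t)$, equation (4.2) gives $\partial_{t_l}\omega_1^{(0)}=B(\cdot,\alpha_l)$ and $\hbar\partial_{t_l}\boldsymbol\varphi=\alpha_l(d\mathbf u)$. The variational formula [16, Theorem 5.1] then states that, at fixed $\lambda$,
$$\partial_{t_l}\omega_n^{(h)}=\omega_{n+1}^{(h)}(\alpha_l,\cdot),\qquad\partial_{t_l}F_h=\omega_1^{(h)}(\alpha_l).\tag{5.3}$$
It applies to germs, since finite jets can be matched by a polynomial multiple of $\Upsilon d\lambda$. At infinity we read $\omega_1^{(0)}$ as $i\,d\Omega$. We need the $F_h$ only up to constants, so the second formula may serve as their definition.

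### 5.2 Sato relation

Put $\ell_z=\int_\infty^z$ and $\mathbf u(z)=\ell_z(d\mathbf u)$, with a path in $\mathbb C_+$ on the physical sheet. Let $E$ be the prime form. Let $\mathsf e\sim k^{-1/2}$ be the suitable constant multiple of $1/(E(z,\infty)\sqrt{d\lambda})$. Define the matrix $\hat\Psi$ with columns
$$\binom{\hat\psi_\pm}{\hat\chi_\pm}=\frac{\mathsf e}{\mathcal Z(0)}\binom{1}{\partial_s}\Big[e^{\pm isp_0}\mathcal Z(\pm\ell_z+s\alpha_0)\Big]_{s=0}.$$

**Lemma 5.1.** *As series in $1/k$, one has $k^{1/2}e^{i(\Omega-\Xi)/\hbar}\hat\psi_+=\mathcal T(\mathbf t+[k])/\mathcal T(\mathbf t)$.*

*Proof.* On odd forms regular at infinity, $\ell_z=\hbar^{-1}\sum_l[k]_l\alpha_l$. By (5.3), the Taylor shift replaces $\mathcal Z(0)$ by $\mathcal Z(\ell_z)$, apart from the first two derivatives of $F_0$. The first contributes $i(\Omega-\Xi)/\hbar$ to the exponent. The second contributes the regularized integral $\frac12B(\ell_z,\ell_z)=\ln(k^{1/2}\mathsf e)$, as in [4, Section 5.3]. ∎

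### 5.3 Reality

**Lemma 5.2.** *On the bands, $\overline{\hat\Psi}=\hat\Psi\sigma_1$. On gap $m$, the matrix $e^{i\pi/4}\hat\Psi e^{-i\pi\varphi_m\sigma_3}$ is real.*

*Proof.* The $\mathfrak g$ zeros of $\theta(\mathbf u(z))$ are the points $a_{2m-1}$, where $\mathbf u=-\frac12(\sum_{i\ge m}\mathbf e_i+\Pi\mathbf e_m)$ is an odd half-period. Comparing divisors gives
$$\mathsf e\,\frac{\theta(\mathbf u)}{\theta(0)}=\prod_{m=1}^{\mathfrak g}(\lambda-a_{2m-1})^{1/4}\prod_{m=0}^{\mathfrak g}(\lambda-a_{2m})^{-1/4}.$$
This has argument $0$ on bands and $-\pi/4$ on gaps.

All the $\omega_n^{(h)}$ are real for the antiholomorphic involution fixing the gaps. This involution fixes $\alpha_0$ and reverses $\mathcal B_m$. Hence $\overline{\mathcal Z(\ell)}=\mathcal Z(\bar\ell)$. On a band, $p_0$ is real and $\bar\ell_z=-\ell_z$ modulo $\mathcal A$-cycles. This proves the first claim.

On gap $m$ we have $\bar\ell_z=\ell_z+\mathcal B_m$, with $\mathcal B_0=0$. Shifting $\mathbf n$ gives
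$$\mathcal Z(\ell\pm\mathcal B_m)=e^{-i\pi\Pi_{mm}\mp2\pi i(\varphi_m+\ell(du_m))}\mathcal Z(\ell).$$
With (5.2), conjugation therefore multiplies $e^{\pm isp_0}\mathcal Z(\pm\ell_z+s\alpha_0)/\theta(\mathbf u)$ by $e^{\mp2\pi i\varphi_m}$, for real $s$. This proves the second claim. ∎

### 5.4 Airy form at the ramification points

The coefficients of $\hat\Psi$ have poles of increasing order at the $a_j$. We show that they are exactly the poles of the Airy series. Let $\varkappa_j$ be the sign of $\xi_j'(a_j)$.

**Proposition 5.3.** *Near an endpoint $a_j$ of gap $m$,*
$$\hat\Psi\,\exp\Big[-\Big(i\pi\varphi_m+\frac{2\varepsilon_j}{3\hbar}\xi_j^{3/2}\Big)\sigma_3\Big]K_{\varepsilon_j}=H_j\,\hat{\mathsf A}_{\varkappa_j}(\xi_j),\tag{5.4}$$
*where $H_j$ is a power series in $\hbar$ and $\lambda-a_j$, with real coefficients periodic in $\boldsymbol\varphi$. Moreover $\det\hat\Psi=-2i$.*

The differential equation in Step 1 is a local version of those in [14, 19].

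*Proof. Step 1: a differential equation.* Write $\omega_1^{(0)}=\mathsf y\,d\lambda=d\phi$, with $\phi(a_j)=0$. Let $B^o=B-\frac12\frac{d\lambda\,d\lambda'}{(\lambda-\lambda')^2}$ be the odd part of $B$, and put $\mathrm{ev}_{z'}(\omega)=\omega(z')/d\lambda'$.

Let $\mathcal L$ be the span of the $\mathcal B_m$, of $\alpha_0$, and of the $\mathrm{ev}_{z'}$ at finite unramified points. For $\ell\in\mathcal L$, let $\beta(z;\ell)$ be the primitive of $B^o(\cdot,\ell)$ which is odd at infinity. Continue
$$\psi(z;\ell)=\mathsf e(z)\exp\big(\phi(z)/\hbar+\beta(z;\ell)+W(\ell_z+\ell)\big)$$
to a punctured neighbourhood of $a_j$. Let derivatives in $s$ refer to $W(\ell_z+\ell+s\,\mathrm{ev}_{z'})$ at $s=0$, and put
$$J_1=\frac{\mathsf y(z')}\hbar+B^o(\mathrm{ev}_{z'},\ell_z+\ell)+\partial_sW,\qquad J_2=-\frac{B(z',z'^*)}{d\lambda'^2}+\partial_s^2W.$$
Apply $\ell_z+\ell$ to the variables $J$ in (5.1), and sum over $h,n$ with weights $\hbar^{2h-2+n}/n!$. The even part of $B$ contributes only a regular term. We find that $J_1^2+J_2$ is a function of $\lambda'$ holomorphic at $a_j$.

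Near $z'=z$, write $J_1=\frac1{2(\lambda'-\lambda)}+\jmath(z',z)$. On the diagonal we have
$$\jmath=\partial_\lambda\ln\psi,\qquad\partial_\lambda\jmath=J_2,$$
where the last derivative acts on $z$ only. The first identity uses $B=d\,d'\ln E$. The second uses $B^o(z',z)=\frac12\frac{d\lambda\,d\lambda'}{(\lambda-\lambda')^2}-B(z',z^*)$. The constant term of $J_1^2+J_2$ at $\lambda'=\lambda$ is therefore $\partial_{\lambda'}\jmath+\jmath^2+\partial_\lambda\jmath=\psi''/\psi$.

Take a small circle around $a_j$, enclosing $\lambda$ and no evaluation point of $\ell$. The residue theorem gives
$$\psi''(z;\ell)=\oint\frac{d\lambda'}{2\pi i(\lambda'-\lambda)}\Big[\Big(\frac{\mathsf y(z')}\hbar+B^o(\mathrm{ev}_{z'},\ell)+\partial_s\Big)^2-\frac{B(z',z'^*)}{d\lambda'^2}\Big]\psi(z;\ell+s\,\mathrm{ev}_{z'})\Big|_{s=0}.$$
This has the form
$$\hbar^2\psi''-\mathsf y^2\psi=\hbar L_1\psi+\hbar^2L_2\psi.\tag{5.5}$$
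The operators $L_i$ differentiate in $\ell$ and integrate against kernels holomorphic in $\lambda$. So they commute with functions of $z$, and they preserve any bound on the pole order at $a_j$ which holds for all $\ell\in\mathcal L$.

*Step 2: cancellation of poles.* Let $f=(\xi_j')^{-1/2}a(\xi_j)$, with the branch for which $\phi=-\frac23\xi_j^{3/2}$. Then $\hbar^2f''/f-\mathsf y^2$ is $\hbar^2$ times a holomorphic function. Also $\hbar f'/f=\mathsf y+O(\hbar)$, and $\mathsf y$ is odd. Separating even and odd parts, order by order, gives a unique decomposition
$$\psi=\mu f+\nu\,\hbar f',\qquad\mu=\sum\hbar^n\mu_n,\quad\nu=\sum\hbar^n\nu_n,$$
with $\mu_n,\nu_n$ meromorphic in $\lambda$. For fixed $n$ their pole orders are bounded independently of $\ell$, because only finitely many forms of the recursion contribute.

Assume that the coefficients of order less than $n$ are holomorphic for all $\ell$. At order $\hbar^{n+1}$, equation (5.5) gives, modulo holomorphic functions,
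$$2\mathsf y^2\nu_n'+(\mathsf y^2)'\nu_n\equiv L_1\mu_n,\qquad2\mu_n'\equiv L_1\nu_n.$$
Let $d_\mu,d_\nu\ge0$ be the largest pole orders of $\mu_n,\nu_n$ over $\ell\in\mathcal L$. If $d_\mu\ge1$, the second relation gives $d_\nu\ge d_\mu+1$. If $d_\nu\ge1$, the first gives $d_\mu\ge d_\nu$, since $\mathsf y^2$ has a simple zero and $1-2d_\nu\ne0$. Hence $d_\mu=d_\nu=0$. By induction, $\mu$ and $\nu$ are holomorphic.

*Step 3: the matrix.* Take $\ell=\mathbf n\cdot\mathcal B+s\alpha_0$, sum over $\mathbf n$ with weights $e^{i\pi\mathbf n\cdot\Pi\mathbf n+2\pi i\mathbf n\cdot\boldsymbol\varphi}$, and apply $1$ and $\partial_s$. Use the physical sheet if $\varepsilon_j=1$. Otherwise use the other sheet, where $\ell_z$, $\beta$ and $\phi$ change sign. This gives the first column of (5.4), with $H_j$ holomorphic.

By Lemma 5.2 this column is real on the gap. Uniqueness of the decomposition makes $H_j$ real. On the band, the two columns of the left side are conjugate. So are those of $\hat{\mathsf A}_{\varkappa_j}$, since $\bar a=i\varkappa b$ when $\arg\zeta=\varkappa\pi$. This gives the second column.

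Each coefficient of $\det\hat\Psi/(-2i)$ is real on the axis by Lemma 5.2, and holomorphic at the $a_j$ by (5.4). The series tends to $1$ at infinity. By Liouville's theorem it equals $1$. ∎

## 6 Proof of Theorem 1.1

All estimates in $\hbar$ below are locally uniform in $\mathbf t$.

### 6.1 An exact $\bar\partial$-equation

Let $\Psi$ be any fundamental matrix of (1.2), with columns $(\psi,\hbar\partial_x\psi)^t$. Define
$$T(\lambda)=\Psi(\mathbf t;\lambda)\,\Psi(Y(\lambda),0,\dots,0;\lambda)^{-1}.$$
The transfer matrix between two fixed points is entire in $\lambda$ and real on the axis. So $T$ is continuous on $\mathbb C$, with $T(\bar\lambda)=\overline{T(\lambda)}$. It satisfies $\mathcal DT=0$, where
$$\mathcal DX=\hbar\,\bar\partial X+(\bar\partial Y)\,X\begin{pmatrix}0&1\\u_0(Y)-\lambda&0\end{pmatrix}.$$
More generally, suppose that $V$ solves the system in (2.1) for some $\mathsf r$, and that $V$ and $H$ are holomorphic in $\lambda$. Then
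$$X=H(\lambda)V(Y,\lambda)^{-1}\quad\Longrightarrow\quad|\mathcal DX|\le|\nabla Y|\,|X|\,|\mathsf r(Y,\lambda)|.\tag{6.1}$$

### 6.2 An approximate solution

Truncate $\hat\Psi$, $\Omega$, $c_m$ and $P$ after order $\hbar^{2M}$, and use the truncated $c_m$ in $\boldsymbol\varphi$. On $\overline{\mathbb C}_+$, put
$$X^{\rm out}=\hat\Psi\,e^{i\sigma_3\Phi/\hbar}\,U(Y,\lambda)^{-1},\qquad\Phi=\Omega-S(Y,\lambda).$$

**Proposition 6.1.** *Given $L$, for $M$ large and $\hbar$ small there is a continuous matrix $X$ on $\mathbb C$, smooth off the axis, such that*
$$|X|+|X^{-1}|\le C\hbar^{-1/3}\langle\lambda\rangle^{1/2},\qquad|\mathcal DX|\le C\hbar^L\langle\lambda\rangle^{-L}.$$
*It equals $X^{\rm out}$ at the points of $\overline{\mathbb C}_+$ at distance at least $2\hbar^{1/3}$ from the edges.*

*Proof.* Let $\rho$ be the distance to the nearest edge.

*The region $\rho\ge\hbar^{1/3}$.* By (3.4), the leading term of $\Phi$ is real. The other coefficients are bounded away from the edges, by Proposition 4.2. Near an edge, the coefficient of $\hbar^{2n}$ is $O(\rho^{3/2-3n})$, by (2.5), (4.1) and Lemma 4.4. Hence $e^{\pm i\Phi/\hbar}$ is bounded. By (5.4), the coefficient of $\hbar^n$ in $\hat\Psi$ is $O(\rho^{-1/4-3n/2})$ there. Since $\hbar\rho^{-3/2}\le\hbar^{1/2}$, the bound on $X^{\rm out}$ follows, and $\det X^{\rm out}=1+o(1)$. The bound on $\mathcal DX^{\rm out}$ follows from (2.1), (6.1) and Lemma 4.4.

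The matrix $X^{\rm out}$ is real on the axis. On a band, $\Phi$ is real and $\bar U=U\sigma_1$. On gap $m$, $\operatorname{Re}\Phi/\hbar=-\pi\varphi_m$ and $e^{i\pi/4}U$ is real. Lemma 5.2 concludes in both cases.

*The region $\rho\le2\hbar^{1/3}$.* Here $Y-Y(a_j)=O(\hbar^{1/3})$. Replace $H_j$, $\xi_j$ and $\zeta$ by their Taylor polynomials of degree $M$ in $\hbar$, $\lambda-a_j$ and $y-Y(a_j)$. Compute $\Gamma$ from the polynomial $\zeta$, and set
$$X^{\rm in}=H_j\,\mathsf A_{\varkappa_j}(\xi_j)\,\mathsf A_-(\zeta)^{-1}\,\Gamma^{-1}\Big|_{y=Y(\lambda)}.$$
This is real on the axis, since the factors $i$ cancel. Its determinant is $1+o(1)$, by (5.4).

For $\rho\le\hbar^{2/3}$, the Airy functions have bounded arguments, so $X^{\rm in}=O(\hbar^{-1/3})$. For $\rho\ge\hbar^{2/3}$, Lemma 4.4 lets us insert the same matrix $\mathsf C$ from (2.4) in both Airy factors. They become $O(\hbar^{-1/6})E_1$ and $O(\hbar^{-1/6})E_2$, with constant determinants, where
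$$E_1=e^{-\frac2{3\hbar}\xi_j^{3/2}\sigma_3},\qquad E_2=e^{-\frac2{3\hbar}\zeta^{3/2}\sigma_3}.$$
By (3.4), $\operatorname{Re}(\xi_j^{3/2}-\zeta^{3/2})=O(\hbar^2)$. So $E_1E_2^{-1}$ is bounded, and again $X^{\rm in}=O(\hbar^{-1/3})$. The matrix $\Gamma\mathsf A_-(\zeta)$ solves the system in (2.1) with $\mathsf r=O(\hbar^{M/3})$. Thus (6.1) bounds $\mathcal DX^{\rm in}$.

*Matching.* Let $\hbar^{1/3}\le\rho\le2\hbar^{1/3}$. The expansions (2.4), (2.5) and (5.4) proceed in powers of $\hbar\rho^{-3/2}$ and of $\rho$. Using (4.1), for any $L'$ and large $M$ we get
$$\hat\Psi e^{i\sigma_3(\Omega-G)/\hbar}K_{\varepsilon_j}=H_j\mathsf A_{\varkappa_j}(\xi_j)\mathsf C+O(\hbar^{L'})E_1,$$
$$Ue^{i\sigma_3(S-G)/\hbar}K_{\varepsilon_j}=\Gamma\mathsf A_-(\zeta)\mathsf C+O(\hbar^{L'})E_2.$$
Since $E_1E_2^{-1}$ is bounded, $X^{\rm out}-X^{\rm in}=O(\hbar^{L'-1})$. Interpolate between the two matrices with a real cutoff of gradient $O(\hbar^{-1/3})$. The result is real on the axis, so it extends continuously by Schwarz symmetry. ∎

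### 6.3 The error estimate

Let $R$ be the first row of $TX^{-1}$. It is continuous on $\mathbb C$. Taking $M$ large, we have
$$\bar\partial R=R\,\mathcal E,\qquad\mathcal E=-\hbar^{-1}(\mathcal DX)X^{-1},\qquad|\mathcal E|\le C\hbar^L\langle\lambda\rangle^{-L-3}.$$

Fix $\hbar$ and let $\lambda\to\infty$ in $\overline{\mathbb C}_+$. Put $\mathsf N=k^{-1/2}\left(\begin{smallmatrix}1&1\\ik&-ik\end{smallmatrix}\right)$. The Jost matrix is $\mathsf N(1+O(1/k))e^{i\sigma_3\Xi/\hbar}$, uniformly in $x\in\mathbb R$ [10]. By (3.4), $\operatorname{Im}(\Xi-kY)=O(1/k)$. So both $T$ and $X$ have the form
$$\mathsf N\big(e^{i\sigma_3(\Xi-kY)/\hbar}+O(1/k)\big)\mathsf N^{-1},$$
with a bounded exponential. It follows that $R\to(1,0)$, and hence
$$R(\lambda)=(1,0)+\frac1\pi\iint_{\mathbb C}\frac{R(\mu)\mathcal E(\mu)}{\lambda-\mu}\,d^2\mu.$$
The integral operator has norm $O(\hbar^L)$ on bounded functions. Therefore $R=(1,0)+O(\hbar^L)$. Expanding the kernel, we also get
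$$R=(1,0)+\sum_{n=1}^LR_n\lambda^{-n}+O(|\lambda|^{-L-1}),\qquad R_n=O(\hbar^L).\tag{6.2}$$

### 6.4 The Jost solution and the tau function

The first row of $T$ is $RX$. Apply it to (2.2) at $y=Y(\lambda)$. Away from $[\lambda_-,\lambda_+]$, we obtain
$$e^{-i\Omega/\hbar}\psi_+(\mathbf t;\lambda)=R\binom{\hat\psi_+}{\hat\chi_+}+O\big(\hbar^M\langle k\rangle^{-M}\big).$$
This proves the last assertion of Theorem 1.1.

Let $\mathsf l_n(\mathbf t)$ be the coefficient of $k^{-n}$ in the logarithm of (1.3). Let $\hat{\mathsf l}_n$ be the corresponding coefficient in Lemma 5.1. The last formula and (6.2) give $\mathsf l_n\sim\hat{\mathsf l}_n$ for every $n$.

All derivatives of $\mathsf l_n$ in the times are differential polynomials in $u$, with coefficients polynomial in $\hbar^{\pm1}$. The conservation laws bound each Sobolev norm of $u$ by a power of $1/\hbar$. The derivatives of the truncations of $\hat{\mathsf l}_n$ obey similar bounds. An error which is $O(\hbar^L)$ for every $L$, with derivatives bounded by fixed powers of $1/\hbar$, has equally small derivatives by interpolation. So $\mathsf l_n\sim\hat{\mathsf l}_n$ may be differentiated.

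By (1.3), $\mathsf l_{2l+1}$ equals $\frac{i\hbar}{2l+1}\partial_{t_l}\ln\tau$ plus a linear combination of derivatives of $\partial_{t_0}\ln\tau,\dots,\partial_{t_{l-1}}\ln\tau$. By Lemma 5.1, the same relation links $\hat{\mathsf l}_{2l+1}$ to $\mathcal T$. Induction on $l$ gives $\partial_{t_l}\ln\tau\sim\partial_{t_l}\ln\mathcal T$, with all derivatives. ∎

## 7 Conclusion

For the KdV hierarchy, the series of Borot and Eynard is the asymptotic expansion of the tau function of the Cauchy problem. The datum enters only through the linear problem of Section 4 and its leading term $w$. All the nonlinear corrections are produced by the topological recursion.

The theorem does not determine the time-independent factor of $\tau$. It is also not uniform near non-regular times, where the transition regimes of [8] occur. The method relies on a self-adjoint Lax operator, so it is natural to try it on the Toda lattice and the defocusing nonlinear Schrödinger equation. We have not treated these.

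## Appendix A Proof of Theorem 1.2

Fix $t_1,\dots,t_r$. The set of non-regular $x$ is closed by Section 3.3. At each such $x$ there is an edge $\lambda_0$ of one of three kinds.

*(a) $Y(\lambda_0)$ is a critical point $y_c$ of $u_0$.* Then $\lambda_0=u_0(y_c)$. By Proposition 3.5, each $y_c$ accounts for at most one $x$. This gives countably many values.

In the other cases $Q(\lambda_0)=Q'(\lambda_0)=0$. We use the countable family of charts whose endpoints, centres and radii are rational.

*(b) $Q''(\lambda_0)\ne0$.* Since $\operatorname{Re}q$ does not change sign, $Q''(\lambda_0)<0$. So $\varrho=0$ near $\lambda_0$, and $w-s_{y^*}$ is harmonic in a small adapted chart. Suppose that two values $x\ne x'$ have this property in the same chart. Then $w'-w$ is harmonic in $D$, and by (3.1) and the minimum principle it has no zero there. On the axis it equals $\varepsilon(v'-v)$, where $v,v'$ are the functions (3.5) at $x,x'$. They are nonnegative and each has a zero, so their difference vanishes somewhere. This contradiction shows that this case gives countably many values.

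*(c) $Q''(\lambda_0)=0$.* Then $q=O(|\lambda-\lambda_0|^{3/2})$. Hence $|v|\le C|\lambda-\lambda_0|^{5/2}$ on $D\cap\mathbb C_+$, for some integer $C$. We may take $\lambda_0$ in the concentric disc of one quarter the radius.

Let $(x,\lambda_0)$ and $(x',\lambda_0')$ share the chart and the integer $C$. Evaluate (3.1) at $\lambda_0+i\rho$, with $\rho>|\lambda_0-\lambda_0'|$. This gives $|x-x'|\rho\le C'\rho^{5/2}$, and so
$$|x-x'|\le C'|\lambda_0-\lambda_0'|^{3/2}.$$
Cutting $D\cap\mathbb R$ into $n$ equal intervals covers these values of $x$ by $n$ sets of diameter $O(n^{-3/2})$. Their dimension is at most $2/3$. Taking the countable union over charts and $C$ ends the proof. ∎

## References

1. Alexandrov A., Bychkov B., Dunin-Barkowski P., Kazarian M., Shadrin S., KP integrability of non-perturbative differentials, arXiv:2412.18592.
2. Allen M., Lindgren E., Petrosyan A., The two-phase fractional obstacle problem, *SIAM J. Math. Anal.* 47 (2015).
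3. Blackstone E., Gassot L., Gérard P., Miller P.D., The Benjamin–Ono equation in the zero-dispersion limit for rational initial data, arXiv:2410.17405.
4. Borot G., Eynard B., Geometry of spectral curves and all order dispersive integrable system, *SIGMA* 8 (2012), 100.
5. Borot G., Eynard B., Orantin N., Abstract loop equations, topological recursion and new applications, *Commun. Number Theory Phys.* 9 (2015).
6. Borot G., Guionnet A., Asymptotic expansion of β matrix models in the multi-cut regime, arXiv:1303.1045.
7. Cherry T.M., Uniform asymptotic formulae for functions with transition points, *Trans. Amer. Math. Soc.* 68 (1950).
8. Claeys T., Grava T., Universality of the break-up profile for the KdV equation in the small dispersion limit using the Riemann–Hilbert approach, arXiv:0801.2326; see also arXiv:0812.4142 and arXiv:0911.5686.
9. Colombo G., Figalli A., Generic regularity of equilibrium measures for the logarithmic potential with external fields, arXiv:2412.15825.
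10. Deift P., Trubowitz E., Inverse scattering on the line, *Comm. Pure Appl. Math.* 32 (1979).
11. Deift P., Venakides S., Zhou X., An extension of the steepest descent method for Riemann–Hilbert problems: the small dispersion limit of the KdV equation, *Proc. Natl. Acad. Sci. USA* 95 (1998).
12. Dickey L.A., *Soliton equations and Hamiltonian systems*, World Scientific, 2003.
13. Dubrovin B., Zhang Y., Normal forms of hierarchies of integrable PDEs, Frobenius manifolds and Gromov–Witten invariants, arXiv:math/0108160.
14. Eynard B., Garcia-Failde E., From topological recursion to wave functions and PDEs quantizing hyperelliptic curves, arXiv:1911.07795.
15. Eynard B., Mariño M., A holomorphic and background independent partition function for matrix models and topological strings, *J. Geom. Phys.* 61 (2011).
16. Eynard B., Orantin N., Invariants of algebraic curves and topological expansion, *Commun. Number Theory Phys.* 1 (2007).
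17. Fernández-Real X., Ros-Oton X., Free boundary regularity for almost every solution to the Signorini problem, *Arch. Ration. Mech. Anal.* 240 (2021).
18. Flaschka H., Forest M.G., McLaughlin D.W., Multiphase averaging and the inverse spectral solution of the Korteweg–de Vries equation, *Comm. Pure Appl. Math.* 33 (1980).
19. Iwaki K., 2-parameter τ-function for the first Painlevé equation, arXiv:1902.06439.
20. Krichever I.M., Method of averaging for two-dimensional "integrable" equations, *Funct. Anal. Appl.* 22 (1988).
21. Kruzhkov S.N., First order quasilinear equations in several independent variables, *Math. USSR Sb.* 10 (1970).
22. Lax P.D., Levermore C.D., The small dispersion limit of the Korteweg–de Vries equation I–III, *Comm. Pure Appl. Math.* 36 (1983).
23. Masoero D., Raimondo A., Semiclassical limit for generalized KdV equations before the gradient catastrophe, arXiv:1107.0461.
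24. McLaughlin K.T.-R., Miller P.D., The $\bar\partial$ steepest descent method for orthogonal polynomials on the real line with varying weights, *Int. Math. Res. Not.* (2008).
25. Olver F.W.J., *Asymptotics and special functions*, Academic Press, 1974.
26. Tsuji M., *Potential theory in modern function theory*, Maruzen, 1959.
27. Venakides S., The Korteweg–de Vries equation with small dispersion: higher order Lax–Levermore theory, *Comm. Pure Appl. Math.* 43 (1990).
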